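\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\L{{\mathbb L}}
\def\one{{\mathbf 1}}
\def\eps{\varepsilon}
\def\vp{\varphi}
\def\vt{\vartheta}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Rate of convergence for the FPUT chain]{Rate of convergence for the
Fermi-Pasta-Ulam-Tsingou chain: a doubly exponential law.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the exponential rate of convergence of the Fermi-Pasta-Ulam-Tsingou
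$\beta$-chain, with a Langevin heat bath at each free end, depends on the number $N$ of particles.
At all temperatures the spectral gap is at most $\exp(-c\,3^{N/2})$. At equal temperatures it is at
least $\exp(-CN3^{N/2})$. The lower bound comes from an extension of the Lyapunov-Poincar\'e method
to fully degenerate processes. The upper bound comes from a trace formula, applied to a periodic
orbit of the stochastic flow which lies near a breather.
\end{abstract}

\maketitle

\section{\bf Introduction, setting and main result.}\label{secintro}

Once a Markov process is known to converge exponentially fast, the next question is the size of the
rate. Bakry, Cattiaux and Guillin \cite{BCG} showed that a Lyapunov function and a local Poincar\'e
inequality give an explicit rate, without any symmetry. They also observed that this does not reach
the \emph{fully degenerate} processes, for which the local Poincar\'e inequality is false. For those
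they had to use the Meyn-Tweedie theory, which gave them no constants.

The classical test case is a chain of oscillators heated at its ends, since the noise acts on two
coordinates however long the chain is. We consider the Fermi-Pasta-Ulam-Tsingou (FPUT) chain of $N$
particles with free ends. Its state is $z=(p_1,r_1,p_2,\dots,r_{N-1},p_N)\in\R^d$, $d=2N-1$, where
$p_i$ is a momentum and $r_i=q_{i+1}-q_i$ is the stretch of a bond. The energy is
$$H(z)=\sum_{i=1}^N\frac{p_i^2}2+\sum_{i=1}^{N-1}W(r_i),\qquad W(r)=\frac{r^2}2+\frac{r^4}4\,.$$
A coefficient $\beta>0$ in front of $r^4$ can be scaled into the temperatures. With the convention
$r_0=r_N=0$, the dynamics is
\begin{equation}\label{eqsde}
\begin{aligned}
dr_i&=(p_{i+1}-p_i)\,dt,\\
dp_i&=\big(W'(r_i)-W'(r_{i-1})\big)\,dt+\one_{i\in\{1,N\}}\,\big(-\gamma p_i\,dt+\sigma_i\,dB^i_t\big).
\end{aligned}
\end{equation}
The index $b$ always runs over $\{1,N\}$. The friction $\gamma$ and the temperatures $T_b$ are
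positive, $\sigma_b^2=2\gamma T_b$, and $B=(B^1,B^N)$ is a planar Brownian motion. We denote by $P_t$
the semi-group, by $L$ its generator, and by $T_{max}$ the larger temperature.
\medskip

Exponential convergence for chains whose interaction grows at least as fast as their pinning is the
outcome of a series of works by Eckmann, Pillet, Rey-Bellet, Hairer, Thomas, Carmona and Cuneo
\cite{EPR,EH,RT,Car,CEHR}. The typical statement is that there is an invariant probability measure
$\pi$ such that, for $0<\theta<1/T_{max}$,
\begin{equation}\label{eqTV}
\|P_t(z,\cdot)-\pi\|_{TV}\ \le\ M\,e^{\theta H(z)}\,e^{-\lambda t}\qquad\text{for all $z$ and $t$}.
\end{equation}
These proofs use compactness arguments and give no value of $\lambda$. Villani listed the quantitative
study of oscillator chains among the open problems of hypocoercivity \cite[Section 9.2]{Vil}. For
pinned harmonic chains, Becker and Menegaki \cite{BM} proved that the gap is of order $N^{-3}$, and that
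an impurity or disorder can make it exponentially small. Menegaki \cite{Men} and recently Lu \cite{Lu}
obtained quantitative results for weak perturbations of a harmonic chain. We know of no estimate of
the gap in terms of $N$, from above or from below, for a chain with a quartic interaction.

Out of equilibrium the invariant measure is not explicit. As in \cite{EH,HM} we therefore work with
a reference Gibbs measure. Fix $0<\theta<1/T_{max}$ and let $\mu_\theta$ be the probability measure
proportional to $e^{-\theta H}dz$.

\begin{definition}\label{defgap}
The spectral gap $\lambda_N$ is the supremum of the $\lambda$ for which there is a constant $M$, which
may depend on $\lambda$ and $N$, such that
$$\Var_{\mu_\theta}(P_tf)\le M e^{-2\lambda t}\,\Var_{\mu_\theta}(f)\qquad\text{for all $t\ge1$ and
$f\in\L^2(\mu_\theta)$}.$$
If $T_1=T_N=T$, then $\pi=\mu_{1/T}$ is invariant, and the relaxation time $t_N$ is the infimum of the
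$t$ such that $\Var_\pi(P_tf)\le e^{-2}\Var_\pi(f)$ for all $f\in\L^2(\pi)$.
\end{definition}

We shall see that $P_t$ is compact on $\L^2(\mu_\theta)$ for $t\ge1$. So $e^{-\lambda_Nt}$ is the
largest modulus of an eigenvalue of $P_t$ on the quotient of this space by the constants.

\begin{theorem}\label{thmmain}
There are positive constants $c$ and $C$, depending only on $\gamma,T_1,T_N,\theta$, such that the
following holds for all large $N$.
\begin{enumerate}
\item[(1)] For arbitrary temperatures, $\lambda_N\le\exp(-c\,3^{N/2})$.
\item[(2)] If $T_1=T_N$, then $1/\lambda_N\le t_N\le\exp(CN3^{N/2})$.
\end{enumerate}
In particular, at equal temperatures, both $\log\log(1/\lambda_N)$ and $\log\log t_N$ are equal to
$$\frac N2\,\log3+O(\log N).$$
\end{theorem}

Part (1) concerns the spectrum, so a large prefactor does not improve the rate.

\begin{corollary}\label{corTV}
For arbitrary temperatures and large $N$, if \eqref{eqTV} holds with some finite $M$, then
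$\lambda\le\exp(-c\,3^{N/2})$.
\end{corollary}

The number $3$ is the degree of the force. At high energy, if one particle hardly moves, then the
amplitude of the next one is at most about the cube root of its amplitude. After $N/2$ steps we find
that the baths always see a fraction $\exp(-C3^{N/2})$ of the energy. This loss does occur, for
localized periodic motions called breathers. Breathers of the quartic chain, and their doubly
exponential tails, are well known in physics \cite{Page,Fla,DEFT}. The idea that breathers obstruct
relaxation is that of Hairer and Mattingly \cite{HM}, who showed that the gap can vanish when the
pinning dominates; see also \cite{CEW} for rotors. In those models the sites decouple at high energy.
In the FPUT chain they do not, and we must use a particular stable breather. Moreover $L$ is not
normal, so a long lived state does not by itself produce a small eigenvalue. A trace formula will
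settle this point.
\medskip

The paper is organized as follows. Section \ref{secLP} contains a general Lyapunov-Poincar\'e criterion
for fully degenerate processes. In Section \ref{secexplicit} we check its hypotheses for the chain.
Section \ref{sectrace} completes the proof of part (2), and reduces part (1) to the existence of a
periodic orbit of the stochastic flow. We build the breather in Section \ref{secbreather} and the
periodic orbit in Section \ref{secorbit}.

Throughout, $N$ is large. The constants $c$, $C$ and those in $O(\cdot)$ do not depend on $N$, and may
change from line to line.

\section{\bf From Lyapunov to Poincar\'e for fully degenerate processes.}\label{secLP}

In this section $P_t$ is any Markov semi-group on $\R^d$ with an invariant probability measure $\mu$,
and $P_t^*$ is its adjoint in $\L^2(\mu)$. We follow the scheme of \cite[Section 3]{BCG}, with the
Dirichlet form replaced by $\|f\|_2^2-\|P_1f\|_2^2$. The local Poincar\'e inequality then follows from
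an overlap condition, of the kind used for random walks in convex bodies \cite{LS}.

\begin{definition}
Let $0<s\le1$ and $\varrho>0$. The semi-group has $(s,\varrho)$-overlap on a set $U$ if, whenever
$z,z'\in U$ and $|z-z'|\le\varrho$, the measures $P_s(z,\cdot)$ and $P_s(z',\cdot)$ dominate a common
measure of mass $1/8$.
\end{definition}

\begin{theorem}\label{thmLP}
Assume that $\mu$ has a log-concave density bounded by $m$. Let $U$ be a compact convex set, of volume
$|U|$, with $\mu(U)\ge1/2$ and on which the semi-group has $(s,\varrho)$-overlap. Put
$$\kappa=64\cdot2^d\,m\,|U|\,\lceil\mathrm{diam}(U)/\varrho\rceil^2 .$$
\begin{enumerate}
\item[(1)] For all $f\in\L^2(\mu)$ with $\int f\,d\mu=0$,
$$\|P_1f\|_2^2\le\kappa\,\big(\|f\|_2^2-\|P_1f\|_2^2\big)+2\int_{U^c}(P_1f)^2d\mu .$$
\item[(2)] If in addition there are $V>0$ and $M>0$ such that $P_1^*V\le MV$ everywhere and
$P_1V\le V/(8M)$ outside $U$, then
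$$\Var_\mu(P_1f)\le\Big(1-\frac3{4(1+\kappa)}\Big)\Var_\mu(f).$$
\end{enumerate}
\end{theorem}

\begin{proof}
Let $g=P_1f$, and let $v(z)$ be the variance of $P_{1-s}f$ under $P_s(z,\cdot)$. Then
$\int v\,d\mu\le\|f\|_2^2-\|g\|_2^2$. For $z,z'\in U$ with $|z-z'|\le\varrho$, we compare $g(z)$ and
$g(z')$ with the average of $P_{1-s}f$ for the common measure, and get
$$(g(z)-g(z'))^2\le16\,(v(z)+v(z')).$$
For general $z,z'\in U$, let $n=\lceil\mathrm{diam}(U)/\varrho\rceil$ and $z_j=z+\frac jn(z'-z)$. Then
$(g(z)-g(z'))^2\le32n\sum_{j=0}^nv(z_j)$. By log-concavity the density satisfies
$\mu(z)\mu(z')\le m\,\mu(z_j)$. In the $j$-th term we take $z_j$ as a variable of integration, in place
of whichever of $z,z'$ has weight at least $1/2$. This gives
$$\int_Ug^2d\mu-\frac1{\mu(U)}\Big(\int_Ug\,d\mu\Big)^2
\le\iint_{U\times U}(g(z)-g(z'))^2\,d\mu\,d\mu\le\kappa\int v\,d\mu .$$
Since $g$ is centered, $(\int_Ug\,d\mu)^2\le\mu(U^c)\int_{U^c}g^2d\mu$, and (1) follows.

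For (2), the Cauchy-Schwarz inequality gives $g^2\le P_1V\cdot P_1(f^2/V)$. Hence
$$\int_{U^c}g^2d\mu\le\frac1{8M}\int\frac{P_1^*V}V\,f^2d\mu\le\frac18\,\|f\|_2^2,$$
and we insert this in (1).
\end{proof}

Note that $\kappa$ involves the volume of $U$, but not the oscillation of the density on $U$. This
saves one exponential in the application.

\section{\bf Explicit constants for the chain.}\label{secexplicit}

Let $F$ be the drift in \eqref{eqsde}, and put $\partial_{q_1}=-\partial_{r_1}$,
$\partial_{q_N}=\partial_{r_{N-1}}$. If $\tilde z$ is obtained from $z$ by subtracting $\sigma_bB^b$ from
$p_b$, then
\begin{equation}\label{eqode}
\frac{d\tilde z}{dt}=F(\tilde z)+\sum_b\sigma_bB^b_t\,(\partial_{q_b}-\gamma\partial_{p_b}).
\end{equation}
Along this equation $\dot H\le C|B_t|(1+H)$. So for every continuous path $B$ the flow
$\Phi_t:z_0\mapsto z_t$ is globally defined and smooth.

\subsection{\bf A Lyapunov function.}

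We call \emph{quartic chain} the system $\dot r_i=p_{i+1}-p_i$, $\dot p_i=r_i^3-r_{i-1}^3$. It conserves
$H_4=\sum p_i^2/2+\sum r_i^4/4$.

\begin{lemma}\label{lemobs}
Every solution of the quartic chain with $1/2\le H_4\le1$ satisfies
$$\int_0^1(p_1^2+p_N^2)\,dt\ \ge\ \delta_N:=\exp(-C3^{N/2}).$$
\end{lemma}

\begin{proof}
By Cauchy's theorem in the supremum norm, each coordinate $f$ of the solution is holomorphic and bounded
by $C$ in a complex neighborhood of $[0,1]$ which does not depend on $N$. For $\ell\ge1$, it is therefore
within $e^{-\ell}$ in $C^1[0,1]$ of a polynomial of degree at most $C\ell$. Markov's inequality for
polynomials gives, with suprema over $[0,1]$,
\begin{equation}\label{eqmarkov}
\sup|f'|\le C\ell^2\,(\sup|f|+e^{-\ell}).
\end{equation}
Suppose that $|p_j|,|r_{j-1}|\le e^{-\ell}$ on $[0,1]$. We have $r_j^3=\dot p_j+r_{j-1}^3$ and
$p_{j+1}=p_j+\dot r_j$. Using \eqref{eqmarkov} twice, we get $|p_{j+1}|,|r_j|\le C\ell^3e^{-\ell/3}$.

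Let $\ell_k=\ell_0(2\cdot3^k-2^k)$, so that $\ell_k/3-\ell_{k-1}=\ell_02^k/6$. If $\ell_0$ is a large
constant, then $C\ell_k^3e^{-\ell_k/3}\le e^{-\ell_{k-1}}$ for all $k\ge1$. Let $n=\lfloor N/2\rfloor$ and
assume that $|p_1|,|p_N|\le e^{-\ell_n}$ on $[0,1]$. Going $n$ steps inward from both ends, we reach all
the coordinates and obtain $H_4\le C\sum_ke^{-2\ell_k}<1/2$, which is false. So $\sup|p_b|>e^{-\ell_n}$ for
some $b$. Since $|\dot p_b|\le C$, the integral is at least $ce^{-3\ell_n}$.
\end{proof}

The passage to the stochastic chain is the argument of Rey-Bellet and Thomas \cite{RT}, in which we keep
track of $N$.

\begin{proposition}\label{proplyap}
Let $0<\theta<1/T_{max}$ and $V=e^{\theta H}$. Then $P_tV\le e^{Ct}V$ for all $t$. Moreover, with
$E_N=\exp(C3^{N/2})$,
$$P_tV\le e^{-\sqrt H}\,V\qquad\text{on $\{H\ge E_N\}$, for $1\le t\le2$.}$$
\end{proposition}

\begin{proof}
By It\^o's formula, $H(z_t)-H(z_0)=\gamma\sum_b\int_0^t(T_b-p_b^2)\,ds+Y_t$, where $Y$ is a local
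martingale with $\langle Y\rangle_t=2\gamma\sum_bT_b\int_0^tp_b^2\,ds$. Choose $k>1$ with
$k\theta T_{max}<1$. Since $\exp(k\theta Y-k^2\theta^2\langle Y\rangle/2)$ is a supermartingale,
H\"older's inequality gives
\begin{equation}\label{eqholder}
\frac{P_tV(z)}{V(z)}\le e^{Ct}\Big(\E_z\exp\Big(-c\int_0^t(p_1^2+p_N^2)\,ds\Big)\Big)^{1-1/k}.
\end{equation}
Let $H(z)=\ell^4\ge E_N$. The process $(\ell^{-1}r(t/\ell),\ell^{-2}p(t/\ell))$ starts with
$1/2\le H_4\le1$. It solves the equations of the quartic chain, up to linear terms with coefficients
$O(1/\ell)$ and to the noise $\ell^{-2}\sigma_bB^b_{t/\ell}$. Outside an event of probability
$Ce^{-c\ell^3}$ we have $\sup_{t\le1/\ell}|B_t|\le\ell$. Gronwall's lemma in the supremum norm then shows
that the process stays within $C/\ell$ of the quartic solution on $[0,1]$. By Lemma \ref{lemobs},
$\int_0^{1/\ell}(p_1^2+p_N^2)\,dt\ge\ell^3\delta_N/2$. So for $1\le t\le2$ the right hand side of
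\eqref{eqholder} is at most $Ce^{-c\delta_N\ell^3}\le e^{-\ell^2}$, provided that the constant in $E_N$ is
large enough.
\end{proof}

\subsection{\bf Small time estimates.}

\begin{lemma}\label{lemsmall}
There is a constant $C_0$ with the following property. Let $E\ge2$, $H(z)\le E$ and
$0<s\le s(E):=(N^NE)^{-C_0}$.
\begin{enumerate}
\item[(1)] The law of $\Phi_s(z)$, restricted to the event $\{\sup_{t\le s}|B_t|\le s^{1/3}\}$, has a
density bounded by $s^{-d^2}$.
\item[(2)] If $|z'-z|\le s^{d+1}$, then $P_s(z,\cdot)$ and $P_s(z',\cdot)$ dominate a common measure of
mass $1/8$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the unit ball around $z$, the field $F$ and its first two derivatives are bounded by $CE$. With our
ordering of the coordinates, $F'$ is tridiagonal and $|\partial_kF_{k+1}|\ge1$.

Let $h_1,\dots,h_d$ be the orthonormal Legendre polynomials of degree less than $d$ on $[0,1]$. On $[0,s]$,
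write
$$B^1_t=\sqrt s\,\sum_jG_j\int_0^{t/s}h_j+B^\perp_t,\qquad G_j=\frac1{\sqrt s}\int_0^sh_j(t/s)\,dB^1_t .$$
The vector $G$ is standard Gaussian and independent of $(B^\perp,B^N)$. On the event in (1), integration by
parts gives $|G|\le d^Cs^{-1/6}\le s^{-1/5}$, and therefore
\begin{equation}\label{eqperp}
\sup_{t\le s}\,(|B_t^\perp|+|B_t^N|)\le3s^{3/10}.
\end{equation}
In particular \eqref{eqperp} has probability at least $1/2$. Fix paths which satisfy it. For
$|z'-z|\le s^{d+1}$ and $|g|\le s^{-1/5}$, let $\Psi_{z'}(g)$ be the value of $\Phi_s(z')$ when $G=g$. The
corresponding trajectory $z_t$ stays within $Cs^{3/10}$ of $z$.

Let $\Delta$ be the diagonal matrix with $\Delta_1=\sigma_1\sqrt s$ and
$\Delta_{k+1}=s\,\partial_kF_{k+1}(z)\,\Delta_k$. Then
$$s\,\Delta^{-1}F'(z_t)\,\Delta=S+O(E^2s^{3/10}),$$
where $S$ is the shift $e_k\mapsto e_{k+1}$, $e_d\mapsto0$. The variational equation gives
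$$\Delta^{-1}\Psi_{z'}'(g)=\Gamma+O(E^2s^{3/10}),\qquad
\Gamma_{kj}=\int_0^1\frac{(1-t)^{k-1}}{(k-1)!}\,h_j(t)\,dt .$$
Up to the factorials $\Gamma\Gamma^T$ is the Hilbert matrix, whose inverse has norm at most $C^d$. So
$\|\Gamma^{-1}\|\le d^{Cd}$. If $C_0$ is large, the map
$$\psi_{z'}=(\Delta\Gamma)^{-1}\big(\Psi_{z'}-\Psi_z(0)\big)$$
thus satisfies $\|\psi_{z'}'-I\|\le s^{1/4}$ on the ball $|g|\le s^{-1/5}$. It is injective there, with
Jacobian between $0.9$ and $1.1$. Since $|\det\Delta\Gamma|\ge d^{-Cd^2}s^{d^2/2}\ge2s^{d^2}$, we get (1).

Next, $|\Psi_{z'}(0)-\Psi_z(0)|\le2s^{d+1}$, so that $|\psi_{z'}(g)-g|\le s+s^{1/4}|g|$. On the ball of
radius $d$, the image of the standard Gaussian law by $\psi_{z'}$ therefore dominates one half of that law.
This ball has Gaussian measure at least $1/2$. The same minorant works for $z'=z$, and we obtain (2) by
integrating over the event \eqref{eqperp}.
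\end{proof}

\subsection{\bf The relaxation time.}\label{subsrelax}

Let $T_1=T_N=T$. The density of $\pi$ is log-concave and bounded by $C^N$. For $E\ge CN$, the convex set
$U=\{H\le E\}$ satisfies $\pi(U)\ge1/2$ and $|U|\le(8E)^N$. By Lemma \ref{lemsmall}, Theorem \ref{thmLP}
applies with $s=s(E)$, $\varrho=s^{d+1}$ and
\begin{equation}\label{eqkappa}
\kappa\le(N^NE)^{CN}.
\end{equation}
The adjoint $P_1^*$ is conjugate to $P_1$ by $p\mapsto-p$, which preserves $V=e^{\theta H}$. So Proposition
\ref{proplyap} gives the hypotheses of Theorem \ref{thmLP}(2) for $E=E_N$. We conclude that
\begin{equation}\label{eqtN}
t_N\le\exp(CN3^{N/2}).
\end{equation}

\begin{remark}\label{remweak}
Without the Lyapunov function, Theorem \ref{thmLP}(1) is a weak Poincar\'e inequality. By iteration it gives
$\|P_nf\|_2^2\le(e^{-n/(1+\kappa)}+2\pi(U^c))\|f\|_\infty^2$ for centered $f$. Here
$\pi(U^c)\le C^Ne^{-E/2T}$. Take $E=N^N$ in \eqref{eqkappa}. We see that an initial law with
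$\log\|h\|_{\L^2(\pi)}$ polynomial in $N$, where $h$ is its density, is close to $\pi$ in total variation
at time $\exp(CN^2\log N)$. The second exponential in Theorem \ref{thmmain} is thus due to states of very
high energy.
\end{remark}

\section{\bf From periodic orbits to the spectral gap.}\label{sectrace}

\begin{proposition}\label{propHS}
For $1\le t\le2$, $P_t$ is a Hilbert-Schmidt operator on $\L^2(\mu_\theta)$, and
$\|P_t\|_{HS}^2\le\exp(CN^23^{N/2})$.
\end{proposition}

\begin{proof}
Start the process at $z$. Let $\nu$ be the first integer $j\ge1$ such that
$2^{-j}\le s(2+H(z_{t-2^{-j}}))$ and such that the increments of $B$ on $[t-2^{-j},t]$ are bounded by
$2^{-j/3}$. By Proposition \ref{proplyap},
$$\P_z(\nu>j)\le C\exp\big(\theta H(z)-\theta N^{-N}2^{j/C_0}\big)+C\exp(-c\,2^{j/3}).$$
This is at most $\exp(-2^{cj})$ for $j\ge C(N\log N+\log(2+H(z)))$. So for each fixed $k$, the $\L^k$ norm
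of $2^{\nu(d^2+1)}$ is at most $(N^N(2+H(z)))^{CN^2}$.

By Lemma \ref{lemsmall}(1) and the Markov property, the law of $z_t$ on $\{\nu=j\}$ has a density
$f_j\le2^{jd^2}$. The transition density $p_t(z,\cdot)=\sum_jf_j$ satisfies
$p_t(z,\cdot)^2\le\sum_j2^jf_j^2$. Choose $\theta<\theta'<1/T_{max}$ and $V=e^{\theta'H}$. By H\"older's
inequality,
\begin{align*}
\int p_t(z,z')^2e^{\theta(H(z')-H(z))}dz'&\le\E_z\big[2^{\nu(d^2+1)}e^{\theta(H(z_t)-H(z))}\big]\\
&\le\big(N^N(2+H(z))\big)^{CN^2}\Big(\frac{P_tV(z)}{V(z)}\Big)^{\theta/\theta'}.
\end{align*}
The integral in $dz$ of the left hand side is $\|P_t\|_{HS}^2$. We conclude with Proposition
\ref{proplyap} and the bound $|\{H\le E\}|\le(8E)^N$.
\end{proof}

By Gelfand's formula, $e^{-\lambda_Nt}$ is now the spectral radius of the compact operator induced by
$P_t$, $t\ge1$, on the quotient by the constants.

\begin{proof}[Proof of Theorem \ref{thmmain}(2)]
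Let $f\in\L^2(\mu_\theta)$ be non constant, with $P_1f-\zeta f$ constant. Since $\theta<1/T$, $f$ belongs
to $\L^2(\pi)$, and $\Var_\pi(P_nf)=|\zeta|^{2n}\Var_\pi(f)$. Hence $|\zeta|\le e^{-1/t_N}$. So
$\lambda_N\ge1/t_N$, and \eqref{eqtN} completes the proof.
\end{proof}

The use of a periodic orbit to force the presence of spectrum is classical for resonances, see for example
\cite{JZ}. For noisy maps, expansions of the trace over periodic orbits are studied in \cite{CDMV}. We need
the following one-sided version.

\begin{proposition}\label{proptrace}
Let $t\ge8$ and let $\mathcal O$ be a bounded open set. Assume that, with probability at least $1/2$,
$\Phi_t$ has a fixed point $z\in\mathcal O$ with $|\det(\Phi_t'(z)-I)|\le1/4$. Then
$\lambda_N\le CN^23^{N/2}/t$.
\end{proposition}

\begin{proof}
We use standard properties of trace ideals \cite{Sim}. The operator $P_t$ is a product of two
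Hilbert-Schmidt operators with non-negative kernels. So it is of trace class, and
$\tr P_t\ge\tr(\one_{\mathcal O}P_t)$.

For $0<h\le1$, let $\omega_h$ be the volume of a ball of radius $h$, and let $I_hf(z)$ be the average of
$\one_{\mathcal O}f$ on the ball of radius $h$ centered at $z$. The operators $I_h$ are Hilbert-Schmidt.
They are uniformly bounded and converge strongly to $\one_{\mathcal O}$. Therefore
$$\tr(\one_{\mathcal O}P_t)=\lim_{h\to0}\tr(I_hP_t)
=\lim_{h\to0}\E\Big[\,\omega_h^{-1}\big|\{z\in\mathcal O:|\Phi_t(z)-z|\le h\}\big|\Big].$$
On the event in the statement, the lower limit of the random variable on the right is at least $4$. By
Fatou's lemma, $\tr P_t\ge2$.

Write $t=ns$ with $n$ an integer and $1\le s\le2$. Let $\zeta_j$ be the eigenvalues of $P_s$ on the quotient
by the constants, with their algebraic multiplicities. Lidskii's theorem says that
$\tr P_t=1+\sum\zeta_j^n$, and Weyl's inequality that $\sum|\zeta_j|^2\le\|P_s\|_{HS}^2$. Thus
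$1\le e^{-\lambda_N(t-2s)}\|P_s\|_{HS}^2$, and we apply Proposition \ref{propHS}.
\end{proof}

\section{\bf A stable breather.}\label{secbreather}

Let $D:\R^N\to\R^{N-1}$ be given by $(Dq)_i=q_{i+1}-q_i$. Its kernel is spanned by $\one=(1,\dots,1)$.
Products and powers of vectors are taken componentwise.

Let $\chi$ solve $\chi''=-\chi^3$ with $\chi(0)=1$, $\chi'(0)=0$. Let $2\varpi$ be its period, so that
$\chi(\cdot+\varpi)=-\chi$. If $u=D^T(Du)^3$, then $q(t)=A\chi(At)\,u$ is a motion of the quartic chain for
every $A$.

\subsection{\bf The profile.}

For even $N$ we take the mode centered on a bond \cite{Page}. For odd $N$ we take two copies of it, so that
the two tails still have the same length.

\begin{lemma}\label{lemprofile}
There is $u\perp\one$ such that, with $\rho=Du$ and $K=3D^T\mathrm{diag}(\rho^2)D$:
\begin{enumerate}
\item[(1)] $u=D^T\rho^3$, $Ku=3u$ and $c\le|u|\le C$;
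\item[(2)] $\eps:=\min_i|\rho_i|=|\rho_1|=|\rho_{N-1}|$ satisfies $0<\eps\le\exp(-c3^{N/2})$, and
$|u_1|=|u_N|=\eps^3$;
\item[(3)] the spectrum of $K$ on $\{\one,u\}^\perp$ is contained in $[c\eps^2/N^2,\,0.99]\cup[3+c,\,5]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We solve
\begin{equation}\label{eqprofile}
\Lambda x_j=x_{j-1}^3+2x_j^3+x_{j+1}^3,\qquad x_0=1,\quad x_{m+1}=0 .
\end{equation}
If $N=2m+2$, we take $|j|\le m$ and impose $x_{-j}=x_j$. If $N=2m+7$, we take $-m-5\le j\le m$ and impose
$x_{-5-j}=-x_j$, so that the unknowns have indices $j\ge-2$. In both cases there are $N-1$ indices.

The equation for $j=0$ defines $\Lambda=2+x_1^3+x_{-1}^3$. Divided by $\Lambda$, the other equations form a
fixed point problem, which we consider on the box
$$0.57\le x_{\pm1}\le0.6,\qquad0\le x_j\le10^{-3^{|j|-2}}\quad\text{for the unknowns with }|j|\ge2 .$$
There $2.37\le\Lambda\le2.44$. The new value of $x_{\pm1}$ increases with $x_{\pm1}$ and $x_{\pm2}$, and
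decreases with $x_{\mp1}$. So it lies between
$$\frac{1+2(0.57)^3}{2+(0.57)^3+(0.6)^3}>0.57\qquad\text{and}\qquad
\frac{1+2(0.6)^3+10^{-3}}{2+(0.57)^3+(0.6)^3}<0.6 .$$
The new value of $x_{\pm2}$ lies in $[0,0.219/2.37]$. For $|j|\ge3$, if $\beta$ is the bound imposed on $x_j$,
the new value lies in $[0,(\beta+3\beta^3)/2.37]$. Brouwer's theorem gives a solution. Going outward in
\eqref{eqprofile}, we see that the unknowns are positive and that $x_{\pm2}\ge0.07$. Going inward from $j=m$,
we get $x_j\le x_{j-1}^3$ for $j\ge2$.

Relabel the indices by $i=1,\dots,N-1$, and set $\rho_i=(-1)^ix_i/\sqrt\Lambda$ and $u=D^T\rho^3$. Then
\eqref{eqprofile} says that $Du=\rho$, and $|u|^2=\sum\rho_i^4$. This proves (1) and (2).

On $\one^\perp$ we have $K\ge3\eps^2D^TD\ge c\eps^2/N^2$. On this space $K$ has the same spectrum as the
symmetric tridiagonal matrix $\tilde K$ with $\tilde K_{ii}=6x_i^2/\Lambda$ and
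$\tilde K_{i,i+1}=3|x_ix_{i+1}|/\Lambda$. The row sums of $\tilde K$ are at most $9.6/2.37<5$. If we delete the
rows and columns where $|x_i|=1$, the row sums are at most $2.34/2.37<0.99$. By interlacing, at most one
eigenvalue exceeds $0.99$ when $N$ is even, and at most two when $N$ is odd. One of them is $3$, with
eigenvector $(x_i|x_i|)$. When $N$ is odd this vector changes sign in the middle. The Rayleigh quotient of
$(x_i^2)$ is then at least $3+12(0.07)^6/(\Lambda\sum x_i^4)$, so the other eigenvalue is at least $3+c$.
\end{proof}

\subsection{\bf Linear stability.}

On an eigenvector of $K$ with eigenvalue $k$, the linearized motion is the Lam\'e equation
\begin{equation}\label{eqlame}
f''+k\chi^2f=0 .
\end{equation}
By a theorem of Yoshida \cite{Yos}, its monodromy matrix over a time $\varpi$ has trace
$2\sqrt2\cos(\frac\pi4\sqrt{1+8k})$. We only use that this trace lies in $(-2,2)$ for
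$k\in(0,1)\cup(3,6)$. The end points $0,1,3,6$ correspond to the solutions $1,\chi,\chi',\chi\chi'$.

Let $\Pi$ and $\Pi_0$ be the orthogonal projections on $u^\perp$ and $\one^\perp$, and let $A\ge1$. Let
$\mathcal X$ be the space of pairs $X=(X^q,X^p)\in\{\one,u\}^\perp\times u^\perp$, with the Euclidean norm
$$\|X\|^2=A^2\langle KX^q,X^q\rangle+|X^p|^2 .$$
We denote by $X^\perp$ the part of $X$ orthogonal to $(0,\one)$. With $(e_i)$ the canonical basis of $\R^N$,
put
$$\mathbf e_b=(0,\Pi e_b),\qquad\mathcal A_0(\vp)X=\big(\Pi_0X^p,\,-A^2\chi(\vp)^2KX^q\big).$$

\begin{lemma}\label{lemlinear}
With constants independent of $A$, the following holds.
\begin{enumerate}
\item[(1)] There is a $\varpi$-periodic family $Q(\vp,\cdot)$ of quadratic forms on $\mathcal X$, bounded
together with its derivatives in $\vp$, such that
$$Q\ge c\|X\|^2,\quad A\,\partial_\vp Q+\partial_XQ\cdot\mathcal A_0X=0,\quad
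\partial_XQ\cdot\mathbf e_b=X^p_b+O(\eps\|X\|).$$
\item[(2)] The monodromy $M^0$ of $\dot X=\mathcal A_0(At)X$ over a time $2\varpi/A$ satisfies
$\|(I-M^0)X\|\ge c\,\eps\|X^\perp\|/N$.
\item[(3)] The equation $w''+\chi^2Kw=-\chi\,\Pi D^T\rho$ has a solution with values in $\{\one,u\}^\perp$
and $w(\cdot+\varpi)=-w$. It is bounded together with its derivatives, and $|w_b'|\le C\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Diagonalize $K$. On a mode with eigenvalue $k$, use the time $\vp=At$ and the coordinates
$Y=(A\sqrt k\,X^q,X^p)\in\R^2$. They satisfy $Y_1'=\sqrt k\,Y_2$ and $Y_2'=-\sqrt k\chi^2Y_1$. If $\bar\chi$ is
the mean of $\chi^2$, the monodromy from $\vp$ to $\vp+\varpi$ is
$$M_k(\vp)=I+\varpi\sqrt k\begin{pmatrix}0&1\\-\bar\chi&0\end{pmatrix}+O(k).$$
The quadratic form $\det(M_k(\vp)Y,Y)$ is conserved. It is definite, because $\det M_k=1$ and
$|\tr M_k|<2$. Define
$$Q_k=\frac{|\det(M_k(\vp)Y,Y)|}{2\varpi\sqrt k}=\frac12\,(\bar\chi Y_1^2+Y_2^2)+O(\sqrt k\,|Y|^2).$$
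We have $Q_k\ge c|Y|^2$ and $|(I-M_k^2)Y|\ge c\sqrt k\,|Y|$. This follows from the expansion for small $k$,
and from compactness on the rest of $(0,0.99]\cup[3+c,5]$. This proves (2).

Let $Q$ be the sum of the $Q_k$ and of $\langle X^p,\one\rangle^2/2N$. By the Cauchy-Schwarz inequality over
the modes, the error in the last identity of (1) is at most $C\langle Ke_b,e_b\rangle^{1/2}\|X\|$. Since
$\langle Ke_b,e_b\rangle=3\eps^2$, this proves (1).

For $k\in[0,0.99]\cup[3+c,5]$, the monodromy of \eqref{eqlame} does not have the eigenvalue $-1$. So $w$
exists mode by mode, with uniform bounds. We have $|Ke_b|\le C\eps^2$ and $|(\Pi D^T\rho)_b|\le C\eps$, hence
$|w_b''|\le C\eps$. As $w_b'$ vanishes somewhere, $|w_b'|\le C\eps$.
\end{proof}

\section{\bf A periodic orbit of the stochastic flow.}\label{secorbit}

Let $\alpha>0$ be a small constant, independent of $N$. Put
\begin{equation}\label{eqscales}
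\tau=\eps^{-\alpha},\quad A=(\eps^3\tau)^{-1/2},\quad a=A\eps,\qquad\text{so that}\quad
A=a^3\tau,\quad A^2|u_b|=1/\tau .
\end{equation}
In the breather of amplitude $A$, every bond oscillates with amplitude at least $a\gg1$. Thermal
fluctuations around it are therefore almost linear. Yet the momenta of the end particles are only of order
$1/\tau$. We shall follow the chain for a time of order $\tau$.

The exponents $C$ in the factors $\tau^C$ below do not depend on $\alpha$. We choose $\alpha$ so small that
all the quantities $\tau^C/a$ that we meet tend to $0$. Note also that $\eps\le1/a$ and that
$\tau\ge\exp(c3^{N/2})\ge e^{N^3}$.

\subsection{\bf Coordinates.}

Write $r=D(\eta u+\xi)$ and $p=yu+v$, with $\eta,y\in\R$ and $(\xi,v)\in\mathcal X$. The Hamiltonian part of
\eqref{eqsde} becomes
\begin{equation}\label{eqsplit}
\begin{aligned}
\dot\eta&=y,&\dot y&=-\eta^3-k_0\eta+f,\\
\dot\xi&=\Pi_0v,\quad&\dot v&=-\eta^2K\xi-\eta\,\Pi D^T\rho-\Pi D^T\mathcal N,
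\end{aligned}
\end{equation}
where
$$k_0=\frac{|\rho|^2}{|u|^2}\le4,\qquad\mathcal N=D\xi+3\eta\rho\,(D\xi)^2+(D\xi)^3,\qquad
f=-\frac{\langle\rho,\mathcal N\rangle}{|u|^2}.$$
For large amplitudes, we describe the oscillator $\ddot\eta=-\eta^3-k_0\eta$ by its frequency $R$ and its
phase $\vp\in\R/2\varpi\Z$. They are defined by $\dot\vp=R$, with $\vp=0$ when $\eta$ is maximal. By scaling,
$$\eta=R\,\tilde\chi(\vp,k_0R^{-2}),\qquad y=R^2\,\partial_\vp\tilde\chi(\vp,k_0R^{-2}),$$
where $\tilde\chi$ is a fixed smooth function and $\tilde\chi(\cdot,0)=\chi$. The Jacobian of
$(R,\vp)\mapsto(\eta,y)$ is $-R^2(1+o(1))$, so that
\begin{equation}\label{eqfields}
\partial_y=R^{-1}f_1\,\partial_R+R^{-2}f_2\,\partial_\vp,\qquad
\partial_\eta=f_3\,\partial_R+R^{-1}f_4\,\partial_\vp,
\end{equation}
with fixed smooth functions $f_i$ of $(\vp,k_0R^{-2})$. Our coordinates are $Z=(\vt,J,X)$, where
$$\vt=A^2\vp,\qquad J=A^2(R-A),\qquad X=\big(\xi-A^{-1}w(\vp),\ v-w'(\vp)\big).$$
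Along a trajectory $\vt$ is lifted to $\R$. We work in the tube $\mathcal T=\{|J|+\|X\|\le\tau^{12}\}$. The
notation $O_*(h)$ stands for a function which is bounded by $\tau^Ch$ on $\mathcal T$, together with its first
derivatives in $Z$.

\begin{lemma}\label{lemtube}
On $\mathcal T$ the following holds.
\begin{enumerate}
\item[(1)] The Hamiltonian flow is given by
$$\dot\vt=A^3+J+O_*(1/a),\qquad\dot J=g,\qquad\dot X=\mathcal A_0(\vp)X+O_*(1/a).$$
Here $g=O_*(1)$, $|g|\le CN(1+\|X\|^2)$ and $|\partial_\vt g|+|\partial_Jg|\le\tau^C/a$.
\item[(2)] The vector field $\partial_{p_b}$ is $(0,0,\mathbf e_b)+O_*(1/a)$. The derivatives of the
components of $\partial_{q_b}$ are bounded by $\tau^C/a$.
\item[(3)] $p_b=X_b^p+u_by+O_*(1/a)$ and $u_by=u_bA^2\chi'(\vp)+O_*(1/a)$.
\item[(4)] Consider $Q(\vp,X)$ as a function of $z$. Its derivative along the Hamiltonian flow is bounded by
$\tau^C/a$, and $\partial_{p_b}Q=X_b^p+O_*(1/a)$.
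\item[(5)] The function $\mathcal E=H-Q$ satisfies $\partial_J\mathcal E>0$ and
$|\nabla_Z\mathcal E|\le\tau^CA$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the definition of the norm, $A|\rho_i|\,|(D\xi)_i|\le C(1+\|X\|)$. Since $A|\rho_i|\ge a$, this gives
$\mathcal N_i=O_*(1/(A|\rho_i|))$. Hence $\mathcal N=O_*(1/a)$ and $f=O_*(1/A)$, and more precisely
$|f|\le CN(1+\|X\|^2)/A$. By \eqref{eqfields}, $\dot\vp=R+R^{-2}f_2f$ and $g=A^2R^{-1}f_1f$. A derivative in
$\vt$ or $J$ is $A^{-2}$ times a derivative in $\vp$ or $R$. This proves the assertions on $\dot\vt$ and $g$.

Next, $\eta=A\chi(\vp)+O_*(1/A)$, $K\xi=O_*(1/A)$ and $\dot\vp=A+O_*(A^{-2})$. So
$\dot X^q=\Pi_0X^p+O_*(A^{-3})\,w'$, and
$$\dot X^p=-A^2\chi^2KX^q-A\big(w''+\chi^2Kw+\chi\,\Pi D^T\rho\big)+O_*(1/a).$$
The bracket vanishes, which proves (1).

In the variables $(\eta,y,\xi,v)$, the fields $\partial_{p_b}$ and $\partial_{q_b}$ are
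$u_b|u|^{-2}\partial_y$ and $u_b|u|^{-2}\partial_\eta$, plus constant vectors of $\mathcal X$. Since
$|u_b|\le A^{-2}$, (2) follows from \eqref{eqfields}. Part (3) follows from Lemma \ref{lemlinear}(3). Part (4)
follows from (1), (2) and Lemma \ref{lemlinear}(1). Finally, at fixed $(\vp,X)$ we have
$\partial_RH=|u|^2(R^3(1+o(1))-f\,\partial_R\eta)$. So $\partial_J\mathcal E$ is positive and of order $A$. By
\eqref{eqsplit}, the other derivatives of $\mathcal E$ are at most $\tau^CA$.
\end{proof}

\subsection{\bf Choice of the period.}

We add the friction to the linearized motion, and set
$$\mathcal A(\vp)X=\mathcal A_0(\vp)X-\gamma\sum_bX_b^p\,\mathbf e_b .$$
Let $M_{\vp}(t,s)$ be the propagator of $\dot X=\mathcal A(\vp+At)X$. Along this equation $\dot Q\le C\eps Q$,
by Lemma \ref{lemlinear}(1). Hence
\begin{equation}\label{eqprop}
\|M_\vp(t,s)\|\le C\qquad\text{for }0\le t-s\le1/\eps .
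\end{equation}
We need a multiple of the period of the breather at which no transverse mode closes up.

\begin{lemma}\label{lemarith}
Let $k=(4d)!$, $\delta=k^{-8}$ and $n_0\ge k^2$. Given at most $d$ complex numbers $\zeta_j$ with
$n_0|1-\zeta_j|\ge1$, there is an integer $n\in[n_0,2n_0]$ such that $|1-\zeta_j^n|\ge\delta$ for all $j$.
\end{lemma}

\begin{proof}
Consider only the $n\in[n_0,2n_0]$ with $n\equiv1$ modulo $k$. Fix $\zeta=\zeta_j$ and call $n$ bad if
$|1-\zeta^n|<\delta$. It suffices to show that the proportion of bad $n$ is at most $1/2d$. This is clear if
any two of them differ by more than $4dk$.

Otherwise $|1-\zeta^m|\le3\delta$ for some $m=lk$ with $1\le l\le4d$. Note that $m\le k^2$ and that all our
$n$ are prime to $m$. Write $\zeta=\zeta_0e^\beta$ with $\zeta_0^m=1$ and $|m\beta|\le4\delta$.

If $n_0|\beta|\le k^{-3}$, the hypothesis forces $\zeta_0\ne1$. Then $|1-\zeta_0^n|\ge4k^{-2}$, and no $n$ is
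bad. Suppose that $n_0|\beta|>k^{-3}$. For bad $n$ we have $|1-e^{nm\beta}|\le2m\delta$, so $nm\beta$ is within
$4k^2\delta$ of $2\pi i\Z$. The points $nm\beta$ are equally spaced, with step at most $4k\delta$, on a segment
of length at least $k^{-2}/2$. The proportion of bad $n$ is therefore $O(k^4\delta)$.
\end{proof}

\begin{lemma}\label{lemtime}
There is $t_*\in[\tau,C\tau]$ such that $At_*\in2\varpi\Z$ and
$\|(I-M_\vp(t_*,0))^{-1}\|\le\tau$ for all $\vp$.
\end{lemma}

\begin{proof}
The spectrum of $M_\vp(2\varpi/A,0)$ does not depend on $\vp$, so we first take $\vp=0$. Let $\zeta$ be an
eigenvalue with $|1-\zeta|\le1/A$, and let $X$ be a unit eigenvector. Since
$M_0(2\varpi/A,0)=M^0+O(1/A)$, Lemma \ref{lemlinear}(2) gives $\|X^\perp\|\le CN/a$. The solution issued from
$X$ then stays within $CN/a$ of $X$ during one period. Its normalized momentum
$m=\langle X^p,\one\rangle/\sqrt N$ has modulus close to $1$, and
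$$\dot m=-\frac\gamma{\sqrt N}\,(X_1^p+X_N^p)=-\frac{2\gamma}N\,m(0)+O(N/a).$$
As $m(2\varpi/A)=\zeta m(0)$, we conclude that every eigenvalue satisfies $|1-\zeta|\ge c/(NA)$.

Apply Lemma \ref{lemarith} with $n_0=A\tau$, and put $t_*=2\varpi n/A$. Then
$|\det(I-M_\vp(t_*,0))|\ge\delta^d$. By \eqref{eqprop}, the inverse has norm at most
$C^d\delta^{-d}\le e^{N^3}\le\tau$.
\end{proof}

\subsection{\bf The stochastic flow in the tube.}

From now on $\Phi_t'$ is the derivative of the flow in the coordinates $Z$.

\begin{lemma}\label{lemderiv}
Let $t\le t_*$. Assume that $|B|\le\tau$ on $[0,t]$, and that a trajectory satisfies $|J|+\|X\|\le\tau^{11}$
on $[0,t]$. Then, at its initial point,
$$\|\Phi_t'\|\le\tau^C,\qquad|\det(\Phi_t'-I)|\le\tau^C/a .$$
\end{lemma}

\begin{proof}
By Lemma \ref{lemtube}(2), the translation $z\mapsto\tilde z$ moves $Z$ by $O(\tau)$, and its derivative is
$I+O(\tau^C/a)$. So we may work with the ordinary differential equation \eqref{eqode}. Along it
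$\vp(s)=\vp_0+As+O(\tau^CA^{-2})$. We also have $\|\partial_\vt\mathcal A\|\le C/A$. By Lemma \ref{lemtube}, the
matrix of its variational equation is
$$\begin{pmatrix}0&1&0\\0&0&\partial_Xg\\0&0&\mathcal A(\vp_0+As)\end{pmatrix}+O(\tau^C/a).$$
By \eqref{eqprop}, the propagator of the first term is bounded by $\tau^C$. It fixes $(1,0,0)$, and its
$X$-component has norm at most $C$. By Duhamel's formula, $\Phi_t'$ differs from it by $O(\tau^C/a)$.

So in an orthonormal basis, the first column of $\Phi_t'-I$ is $O(\tau^C/a)$, the first two rows are
$O(\tau^C)$, and the other rows are $O(1)$. We factor $\tau^C/a$ out of the first column and apply Hadamard's
inequality to the rows. The determinant is at most $C^N\tau^C/a$, and $C^N\le\tau$.
\end{proof}

Consider the set of initial points
$$\mathcal B=\{0\le\vp_0\le\varpi,\ \ |J_0|\le\tau^{10},\ \ \|X_0\|\le\tau^3\}.$$

\begin{lemma}\label{lemflow}
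With probability at least $1/2$, we have $|B|\le\tau$ on $[0,t_*]$, and the following statements hold
simultaneously for all initial points in $\mathcal B$.
\begin{enumerate}
\item[(1)] $|J_t|+\|X_t\|\le\tau^{11}$ for $t\le t_*$.
\item[(2)] $|\vt_{t_*}-\vt_0-A^3t_*-t_*J_0|\le\tau^{10}$.
\item[(3)] $\|X_{t_*}-M_{\vp_0}(t_*,0)X_0\|\le\tau^{3/2}$.
\item[(4)] $\mathcal E(z_{t_*})-\mathcal E(z_0)$ is positive on one of the faces $\{\vp_0=0\}$,
$\{\vp_0=\varpi\}$, and negative on the other.
\end{enumerate}
\end{lemma}

\begin{proof}
We first fix the initial point and stop the process when it leaves $\mathcal T$. We discard events of total
probability at most $CNe^{-c\tau}$. In particular, each stochastic integral below whose integrand is bounded by
$h$ may be assumed to be bounded by $h\tau$ on $[0,t_*]$.

By Lemma \ref{lemtube}(3) and (4), $\partial_{p_b}Q=p_b+O(1/\tau)$ and $\partial_{p_b}^2Q=1+O(\tau^C/a)$. Since
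$\theta T_{max}<1$, it follows that $Le^{\theta Q}\le Ce^{\theta Q}$ on $\mathcal T$. The maximal inequality for
supermartingales gives $Q(z_t)\le Q(z_0)+C\tau$, hence $\|X_t\|\le C\tau^3$.

By Lemma \ref{lemtube} and It\^o's formula, up to terms $O(\tau^C/a)\,dt$ and $O(\tau^C/a)\,dB$,
\begin{gather*}
d\vt=(A^3+J)\,dt,\qquad dJ=g\,dt,\\
dX=\mathcal A(\vp)X\,dt+\sum_b\mathbf e_b\,(\sigma_b\,dB^b-\gamma u_by\,dt).
\end{gather*}
Thus $|J_t-J_0|\le CN\tau^7$, and the process does not leave $\mathcal T$ before $t_*$. We get (1) with the bound
$2\tau^{10}$, and (2) with the bound $\tau^9$. We also get $\vp_t=\vp_0+At+O(\tau^CA^{-2})$, so that
$\mathcal A(\vp)$ may be replaced by $\mathcal A(\vp_0+At)$ in the last equation. Duhamel's formula and
\eqref{eqprop} give (3) with the bound $CN\tau$.

For (4), Lemma \ref{lemtube} shows that $\partial_{p_b}\mathcal E=u_by+O(\tau^C/a)$. It also shows that
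$\partial_{p_b}^2\mathcal E$, and the derivative of $\mathcal E$ along the Hamiltonian flow, are $O(\tau^C/a)$. Up
to the same errors as above,
$$d\mathcal E=\sum_bu_by\,(\sigma_b\,dB^b-\gamma p_b\,dt).$$
Since $y=\dot\eta$, we have $\int u_by\,p_b\,dt=[u_b\eta\,p_b]-\int u_b\eta\,dp_b$. Here $|u_b\eta|\le C/(A\tau)$.
The drift of $p_b$ is at most $Ca^3$, because $|r_1|,|r_{N-1}|\le Ca$. By \eqref{eqscales} the friction term is
$O(1/\tau)$. Therefore
\begin{equation}\label{eqsignal}
\begin{gathered}
\mathcal E(z_{t_*})-\mathcal E(z_0)=G(\vp_0)+O(1/\tau),\\
G(\vp)=\sum_b\sigma_bu_bA^2\int_0^{t_*}\chi'(\vp+At)\,dB_t^b .
\end{gathered}
\end{equation}
The variable $G(0)=-G(\varpi)$ is Gaussian, with variance at least $c/\tau$. So $|G(0)|\ge\tau^{-3/4}$ with
probability tending to $1$, and this event does not depend on the initial point.

It remains to obtain uniformity. Take a net of $\mathcal B$ of mesh $a^{-10}$ in the coordinates $Z$, which
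contains nets of the two faces in (4). It needs at most $a^{CN}$ points, and $a^{CN}Ne^{-c\tau}\to0$. So with
probability tending to $1$, the above bounds hold at all the points of the net. Consider the trajectories issued
from the ball of radius $a^{-10}$ around such a point. As long as they all satisfy (1), Lemma \ref{lemderiv} keeps
them within $\tau^Ca^{-10}$ of the central one. Hence they satisfy (1) up to time $t_*$. Then (2), (3) and
\eqref{eqsignal} on the two faces extend to them, because $\|\partial_{\vt_0}M_{\vp_0}(t_*,0)\|\le C\tau/A$ and
$|\nabla_Z\mathcal E|\le\tau^Ca^3$.
\end{proof}

\subsection{\bf End of the proofs.}

\begin{proof}[Proof of Theorem \ref{thmmain}(1)]
On the event of Lemma \ref{lemflow}, consider the continuous map on $\mathcal B$
$$\Xi=\Big(\pm\big(\mathcal E(z_{t_*})-\mathcal E(z_0)\big),\ \ \vt_{t_*}-\vt_0-A^3t_*,\ \
(I-M_{\vp_0}(t_*,0))^{-1}(X_0-X_{t_*})\Big).$$
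We choose the sign so that the first component is negative for $\vp_0=0$ and positive for $\vp_0=\varpi$. The
second component has the sign of $J_0$ when $|J_0|=\tau^{10}$. By Lemma \ref{lemtime}, the third is within
$\tau^{5/2}$ of $X_0$. So $\Xi$ points strictly outward on the boundary of each of the three factors of
$\mathcal B$. Brouwer's theorem, applied to the projection of $Z-\Xi(Z)$ on $\mathcal B$, gives a zero of $\Xi$.

At this zero, $X$ and $\mathcal E$ come back to their initial values at time $t_*$. So does $\vp$, since
$At_*\in2\varpi\Z$. As $\partial_J\mathcal E>0$, so does $J$. We have found a fixed point of $\Phi_{t_*}$. At a fixed
point $\det(\Phi_{t_*}'-I)$ does not depend on the coordinates, and by Lemma \ref{lemderiv} its modulus is at most
$1/4$. Proposition \ref{proptrace} gives
$$\lambda_N\le CN^23^{N/2}/\tau\le\exp(-c\,3^{N/2}).\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{corTV}]
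The adjoint of $P_1$ in $\L^2(\mu_\theta)$ has an eigenvector $h$ of mean zero whose eigenvalue has modulus
$e^{-\lambda_N}$. The complex measure $\nu=h\mu_\theta$ has mass zero, and satisfies
$\|\nu P_n\|_{TV}=e^{-\lambda_Nn}\|\nu\|_{TV}$ and $|\nu|\le e^{\lambda_N}|\nu|P_1$.

The functions $V_k=\min(e^{\theta H},ke^{\theta H/4})$ are $|\nu|$-integrable. By Proposition \ref{proplyap},
$P_1V_k\le\frac12e^{-\lambda_N}V_k+M'$ with $M'$ independent of $k$. Integrating and letting $k\to\infty$, we get
$\int e^{\theta H}d|\nu|<\infty$. Then \eqref{eqTV} shows that $e^{\lambda n}\|\nu P_n\|_{TV}$ is bounded, so
$\lambda\le\lambda_N$.
\end{proof}

\begin{remark}
Three points are left open. First, the two bounds on $\log(1/\lambda_N)$ differ by a factor of order $N$. Second,
the lower bound on $\lambda_N$ uses the Gibbs measure, and we do not know whether it holds when $T_1\ne T_N$.
Third, we have not treated fixed ends, pinning, or other polynomial interactions. For an interaction of degree
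$2l$ we expect the base $3$ to become $2l-1$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BCG} D. Bakry, P. Cattiaux and A. Guillin. Rate of convergence for ergodic continuous Markov processes:
Lyapunov versus Poincar\'e. \emph{J. Funct. Anal.}, 254:727--759, 2008.

\bibitem{BM} S. Becker and A. Menegaki. The optimal spectral gap for regular and disordered harmonic networks of
oscillators. \emph{J. Funct. Anal.}, 282:109286, 2022.

\bibitem{Car} P. Carmona. Existence and uniqueness of an invariant measure for a chain of oscillators in contact
with two heat baths. \emph{Stochastic Process. Appl.}, 117:1076--1092, 2007.

\bibitem{CEHR} N. Cuneo, J.-P. Eckmann, M. Hairer and L. Rey-Bellet. Non-equilibrium steady states for networks of
oscillators. \emph{Electron. J. Probab.}, 23, no. 55, 2018.

\bibitem{CEW} N. Cuneo, J.-P. Eckmann and C. E. Wayne. Energy dissipation in Hamiltonian chains of rotators.
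\emph{Nonlinearity}, 30:R81--R117, 2017.

\bibitem{CDMV} P. Cvitanovi\'c, C. P. Dettmann, R. Mainieri and G. Vattay. Trace formulas for stochastic evolution
operators: weak noise perturbation theory. \emph{J. Stat. Phys.}, 93:981--999, 1998.

\bibitem{DEFT} B. Dey, M. Eleftheriou, S. Flach and G. P. Tsironis. Shape profile of compactlike discrete breathers
in nonlinear dispersive lattice systems. \emph{Phys. Rev. E}, 65:017601, 2001.

\bibitem{EH} J.-P. Eckmann and M. Hairer. Non-equilibrium statistical mechanics of strongly anharmonic chains of
oscillators. \emph{Comm. Math. Phys.}, 212:105--164, 2000.

\bibitem{EPR} J.-P. Eckmann, C.-A. Pillet and L. Rey-Bellet. Non-equilibrium statistical mechanics of anharmonic
chains coupled to two heat baths at different temperatures. \emph{Comm. Math. Phys.}, 201:657--697, 1999.

\bibitem{Fla} S. Flach. Existence of localized excitations in nonlinear Hamiltonian lattices. \emph{Phys. Rev. E},
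51:1503--1507, 1995.

\bibitem{HM} M. Hairer and J. C. Mattingly. Slow energy dissipation in anharmonic oscillator chains. \emph{Comm. Pure
Appl. Math.}, 62:999--1032, 2009.

\bibitem{JZ} L. Jin and M. Zworski. A local trace formula for Anosov flows. \emph{Ann. Henri Poincar\'e}, 18:1--35,
2017.

\bibitem{LS} L. Lov\'asz and M. Simonovits. Random walks in a convex body and an improved volume algorithm.
\emph{Random Structures Algorithms}, 4:359--412, 1993.

\bibitem{Lu} J. Lu. Log-Sobolev inequalities for boundary-driven anharmonic chains. arXiv:2607.13953, 2026.

\bibitem{Men} A. Menegaki. Quantitative rates of convergence to non-equilibrium steady state for a weakly anharmonic
chain of oscillators. \emph{J. Stat. Phys.}, 181:53--94, 2020.

\bibitem{Page} J. B. Page. Asymptotic solutions for localized vibrational modes in strongly anharmonic periodic
systems. \emph{Phys. Rev. B}, 41:7835--7838, 1990.

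\bibitem{RT} L. Rey-Bellet and L. E. Thomas. Exponential convergence to non-equilibrium stationary states in classical
statistical mechanics. \emph{Comm. Math. Phys.}, 225:305--329, 2002.

\bibitem{Sim} B. Simon. \emph{Trace ideals and their applications}. Second edition, Amer. Math. Soc., 2005.

\bibitem{Vil} C. Villani. Hypocoercivity. \emph{Mem. Amer. Math. Soc.}, 202, no. 950, 2009.

\bibitem{Yos} H. Yoshida. A type of second order linear ordinary differential equations with periodic coefficients for
which the characteristic exponents have exact expressions. \emph{Celestial Mech.}, 32:73--86, 1984.

\end{thebibliography}

\end{document}
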